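\documentclass{amsart}

\title[Basins with Boundaries of Positive Volume]{Basins of H\'enon Maps with Boundaries of Positive Volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\cv}{\operatorname{cv}}
\newcommand{\e}{\epsilon}

\begin{document}

\begin{abstract}
We show that the basin of an attracting fixed point of a single polynomial automorphism of $\CC^2$ can have a boundary of positive $4$-dimensional measure near each of its points. In particular the Julia set $J^+$ of a H\'enon map can have positive volume. Examples exist for every dissipative Jacobian, and they are dense in an open set of H\'enon maps with that Jacobian and any given large degree.
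\end{abstract}

\maketitle

\section{Introduction}

A Fatou-Bieberbach domain is a proper subdomain of $\CC^2$ that is biholomorphic to $\CC^2$. The classical source of such domains is iteration: by Rosay and Rudin \cite{rr}, an attracting fixed point of an automorphism of $\CC^2$ has a basin biholomorphic to $\CC^2$. The simplest automorphisms for which the basin is a proper subset are the H\'enon maps
$$
f(z,w)=(p(z)+bw,\ z),
$$
where $b\neq0$ and $p$ is a polynomial of degree at least $2$.

The boundary of a Fatou-Bieberbach domain can be smooth, as was shown by Stens\o nes \cite{st}. Wolf \cite{wo} obtained every Hausdorff dimension in $(3,4)$ from basins of H\'enon maps, and Astorg and Bianchi \cite{ab} found H\'enon Julia sets of dimension arbitrarily close to $4$ by perturbing semi-parabolic maps. Peters and Wold \cite[Theorem 1]{pw} constructed a Fatou-Bieberbach domain $\Omega$ such that $\partial\Omega=\partial\overline\Omega$ has positive $4$-dimensional measure near each of its points. Their domain is the basin of an infinite sequence of automorphisms, and a new automorphism is chosen for each new piece of the boundary. This suggests two questions:

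1) Can such a domain be the basin of a single automorphism?

2) Can that automorphism be polynomial?

We answer both questions positively.

\begin{theorem}\label{main}
Let $0<|b|<1$ and $N\ge1$. For every large enough $d$ there is a non-empty open set $\cU$ of polynomials of degree $d$ such that the following holds for a dense set of $p\in\cU$. The map $f(z,w)=(p(z)+bw,z)$ has at least $N$ attracting fixed points. Their basins are Fatou-Bieberbach domains $\Omega$ with one common boundary $\partial\Omega=\partial\overline\Omega$, and this boundary has positive $4$-dimensional Lebesgue measure in every neighborhood of each of its points.
\end{theorem}

The condition on $b$ cannot be relaxed, since $f$ has Jacobian $-b$. The common boundary is the forward Julia set $J^+$, and to our knowledge these are the first H\'enon maps for which $J^+$ is shown to have positive volume. In one variable, polynomial Julia sets of positive area were found by Buff and Ch\'eritat \cite{bc} and by Avila and Lyubich \cite{al}. We use neither their results nor their methods.

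Although Theorem \ref{main} is about one map, the proof is non-autonomous. Put
$$
\cQ=\{z^2+c_1z+c_0 \mid |c_1|\le2,\ |c_0|\le1\},\qquad \e_k=10^{-6}4^{-k},
$$
and let $\DD$ be the unit disc. An \emph{approximate orbit} of a sequence $Q_0,Q_1,\ldots\in\cQ$ is a sequence of holomorphic functions $Z_k:\DD\to\CC$ with $Z_0(\zeta)=\zeta$, such that
$$
|Z_{k+1}(\zeta)-Q_k(Z_k(\zeta))|\le\e_k\quad\text{whenever}\quad |Z_0(\zeta)|,\ldots,|Z_k(\zeta)|\le10 .
$$

\begin{theorem}\label{plane}
There is a sequence $Q_0,Q_1,\ldots\in\cQ$ such that, for every approximate orbit, the boundary in $\DD$ of
$$
E=\{\zeta\in\DD\mid |Z_k(\zeta)|\le10\text{ for all }k\}
$$
has positive area.
\end{theorem}

Sequences of quadratic polynomials with Julia sets of positive area are due to Benedicks, Jones, Jonsson and Yampolsky; see Comerford \cite{co}, who extends their construction, and the recent paper \cite{pa}. As far as we know, the device of discarding only the cusp of a parabolic basin also originates in that construction. What we add in Theorem \ref{plane} is that the errors $\e_k$ are fixed in advance.

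The next theorem finds any sequence in $\cQ$ inside the dynamics of one H\'enon map. The set $\cU$ is defined in Section \ref{tangencies}.

\begin{theorem}\label{realize}
Let $Q_0,Q_1,\ldots\in\cQ$. For a dense set of $p\in\cU$ there are constants $C>0$ and $1<\Theta<2$, integers $0=n_0<n_1<\cdots$, and affine functions $\chi_k:\CC^2\to\CC$ with $|\chi_k(x)|\le(1+\|x\|)\exp(C\Theta^k)$, such that the functions $Z_k=\chi_k\circ f^{n_k}$ have the following property.

For every open set $V$ that meets $J^+$ there are an integer $n$ and an injective holomorphic map $\phi:\DD^2\to f^n(V)$ with $Z_0(\phi(\zeta',\zeta))=\zeta$. If $x\in\phi(\DD^2)$ and $|Z_i(x)|\le10\exp(\Theta^i)$ for all $i\le k$, then
$$
|Z_{k+1}(x)-Q_k(Z_k(x))|\le\e_k\quad\text{and}\quad f^t(x)\in\DD^2\ \text{ for }0\le t\le n_{k+1}.
$$
\end{theorem}

The closest earlier work is the construction of wandering Fatou components by Berger and Biebler \cite{bb}, which builds on Colli and Vargas \cite{cv} and Kiriki and Soma \cite{ks}. We take its basic mechanism: orbits pass along a chain of near-tangencies at geometrically growing times, finitely many parameters are adjusted in turn, and the rescaled passages are nearly quadratic. In \cite{bb} it suffices to make the constant terms of these quadratic maps small. We must prescribe them, and for this we follow each quadratic passage by a nearly linear one that resets the scale. The tangencies come from a version of Newhouse's gap lemma \cite{ne}; producing persistent tangencies in $\CC^2$ by Runge approximation is an idea of Buzzard \cite{bu}. We prove everything that we need from these constructions.

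Section 2 collects notation and known facts. Section 3 contains the proof of Theorem \ref{plane}. In Section 4 we construct the set $\cU$, and in Section 5 we prove Theorem \ref{realize}. In Section 6 we combine the two theorems to obtain Theorem \ref{main}.

\section{Preliminaries}

We write $D(c,r)$ for the open disc with center $c$ and radius $r$, and $f^n$ for the $n$-th iterate of $f$. We identify an orbit of $f$ with a sequence satisfying
$$
z_{t+1}=p(z_t)+bz_{t-1},
$$
so that $f(z_t,z_{t-1})=(z_{t+1},z_t)$. Two consecutive terms determine the sequence.

Let $K^+$ be the set of points with bounded forward orbit, and let $J^+=\partial K^+$. Both sets are closed and invariant under $f$ and $f^{-1}$. If $R$ is large and $|z_t|\ge\max(|z_{t-1}|,R)$, then $|z_{t+1}|\ge2|z_t|$ and the orbit escapes. Hence $K^+\neq\CC^2$, and the forward iterates are uniformly bounded on every bounded subset of $K^+$.

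We use the following results of Bedford and Smillie \cite{bs}.

\begin{theorem}\label{BS}
Let $f$ be a H\'enon map. The stable manifold of any saddle fixed point is a dense subset of $J^+$. The boundary of the basin of any attracting fixed point is equal to $J^+$.
\end{theorem}

Finally, for $Q\in\cQ$ we have
\begin{equation}\label{escape}
|z|\ge10,\quad |z'-Q(z)|\le1\quad\Longrightarrow\quad |z'|\ge|z|^2/2 .
\end{equation}

\section{Sequences of Quadratic Polynomials}

Let $\Delta=D(0,1/10)$. We first make a fine net of points in $\Delta$ escape while losing little area.

\begin{lemma}\label{block}
For every $\eta>0$ there are a finite composition $G$ of maps in $\cQ$, a compact set $K\subset\Delta$ and a finite set $Y\subset\Delta$ such that:

(i) $\area(\Delta\setminus K)<\eta$, and $|G|<1/200$ and $G'\ne0$ on $K$;

(ii) $|G|>10$ on $Y$, and $Y$ meets every disc of radius $\eta$ centered in $\Delta$.
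\end{lemma}

\begin{proof}
Choose finitely many discs in $\Delta$ such that every disc of radius $\eta$ centered in $\Delta$ contains one of them. Let $\eta'\in(0,\eta)$ be smaller than the area of each. We treat these discs one at a time, keeping the property that
$$
U=\{z\in\Delta\mid |G(z)|<1/200\}\quad\text{satisfies}\quad\area(\Delta\setminus U)<\eta' .
$$
Let $P_0(z)=z/2+z^2$. We start with $G=P_0^{10}$, for which $U=\Delta$.

The next disc contains a point $y\in U$. For $M\ge1$ put
$$
G_M=P_0^M\circ G-P_0^M(G(y))+4^{-M}.
$$
This is again a composition of maps in $\cQ$. Let $\psi=\lim2^MP_0^M$ be the Koenigs function of $P_0$. On $U$ we have $2^MG_M\to\psi\circ G-\psi(G(y))$. The limit is holomorphic and nowhere locally constant, so it is non-real almost everywhere. Thus for almost every $z\in U$ the points $G_M(z)$ tend to $0$ in a non-real direction.

The parabolic basin of $P_1(z)=z+z^2$ contains all small $z\ne0$ outside any given sector around the positive real axis. Indeed, in the coordinate $w=-1/z$ the map is $w\mapsto w+1+1/(w-1)$. For small $\tau>0$ and large $R$ the sector $|\arg(w-R)|<\pi-\tau$ is invariant, and orbits in it tend to infinity.

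We can therefore fix $M$ such that $G_M$ maps $\Delta$ into this basin, apart from a set of area less than $\eta'$. The point $G_M(y)=4^{-M}$ is positive, so it escapes under $P_1$. We replace $G$ by $P_1^{M'}\circ G_M$ with $M'$ large. Then the area condition holds again and $|G(y)|>10$. By \eqref{escape} the points chosen earlier still satisfy $|G|>10$.

When all discs have been treated, let $Y$ be the set of chosen points, and let $K$ be a large compact subset of $U\setminus\{G'=0\}$.
\end{proof}

The composition in Lemma \ref{block} tolerates only very small errors. We will therefore postpone it by repeating two fixed maps many times, in the spirit of the repetitions in \cite{pw}. The maps are chosen so that the distortion does not depend on the length of the delay.

\begin{proof}[Proof of Theorem \ref{plane}]
We construct integers $0=k_0<k_1<\cdots$, the maps $Q_k$ for $k<k_n$, and non-increasing positive numbers $r_n$ and $\delta_n$ with $r_n\to0$. Given an approximate orbit, we call $\zeta$ \emph{$n$-good} if $D(\zeta,r_n)\subset\DD$, if $|Z_{k_n}'(\zeta)|\ge\delta_n$, and if on $D(\zeta,r_n)$ we have
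$$
|Z_i|\le10\ \text{ for } i\le k_n,\qquad |Z_{k_n}|\le1/100 .
$$
Let $E_n$ be the closed set of points that are $i$-good for all $i\le n$. We take $r_0=1/200$ and $\delta_0=1$, so that $E_0=\overline D(0,1/200)$. We will arrange that
\begin{equation}\label{small}
\e_{k_n}\le r_n\delta_n/100,
\end{equation}
which is true for $n=0$, and that for every approximate orbit, whatever the later maps are,
\begin{align}
&\area(E_n\setminus E_{n+1})\le2^{-n-2}\area(E_0),\label{loss}\\
&D(\zeta,r_n)\not\subset E\quad\text{for every }\zeta\in E_n.\label{holes}
\end{align}
Then $\bigcap E_n$ has positive area and lies in the boundary of $E$, as required.

Suppose that $k=k_n$, $r=r_n$ and $\delta=\delta_n$ have been chosen. We append $M$ copies of $z/2+z^2$, followed by $M$ copies of $2z+z^2$. The number $M$ will be chosen last.

Let $\zeta\in E_n$. For $0\le i\le2M$ put $s_i=2^{-\min(i,2M-i)}$ and $W_i=Z_{k+i}/s_i$. On $D(\zeta,r)$ we can write
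$$
W_{i+1}=W_i+\gamma_iW_i^2+e_i,\qquad \gamma_i=s_i^2/s_{i+1},\qquad \sum\gamma_i<5 .
$$
Here $e_i$ is holomorphic, and $|e_i|\le2^{i+1}\e_{k+i}$ as long as the orbit has stayed in $\overline D(0,10)$. By \eqref{small} the sum of these bounds is at most $4\e_k\le r\delta/25\le1/2500$. Induction on $i$ now gives
$$
|W_i|\le\frac1{100}+\frac5{2500}+\frac1{2500}<\frac1{50}.
$$
We have $W_{i+1}'=(1+2\gamma_iW_i)W_i'+e_i'$, where $\sum|2\gamma_iW_i|\le1/5$, and $\sum|e_i'(\zeta)|\le\delta/25$ by Cauchy's estimate. Hence $W=Z_{k+2M}$ satisfies
$$
|W|\le1/50\ \text{ on }D(\zeta,r),\qquad |W'(\zeta)|\ge\delta/2 .
$$

It follows that there is an $r'\in(0,r/2)$, depending only on $r$ and $\delta$, such that $|W'-W'(\zeta)|\le\delta/4$ on $D(\zeta,r')$. So $W$ is injective on this disc, and the image contains $D(W(\zeta),r'\delta/4)$. In particular $W$ takes each value at most $9/r'^2$ times on $E_n$, and for measurable $S\subset\CC$ we get
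\begin{equation}\label{pull}
\area(E_n\cap W^{-1}(S))\le36(r'\delta)^{-2}\area(S).
\end{equation}

Apply Lemma \ref{block} with $\eta<r'\delta/4$ so small that $36(r'\delta)^{-2}\eta\le2^{-n-2}\area(E_0)$. Append the factors of $G$ to the sequence, and let $k_{n+1}$ be the new length. Choose $\tau\in(0,1)$ such that $|G'|\ge\tau$ on $K$ and $|G|<1/200$ on the closed $\tau$-neighborhood $K_\tau$ of $K$. By \eqref{escape} all partial compositions of $G$ have modulus less than $10$ on $K_\tau$. Put $r_{n+1}=\tau r/2$ and $\delta_{n+1}=\tau\delta/4$. None of $G$, $K$, $Y$, $r_{n+1}$, $\delta_{n+1}$ depends on $M$ or on the approximate orbit.

As $M\to\infty$, the errors allowed while $G$ is applied tend to $0$. Suppose that $\zeta\in E_n$ and $W(\zeta)\in K$. Then $W(D(\zeta,r_{n+1}))\subset K_\tau$ by the Schwarz lemma. So on $D(\zeta,r_{n+1})$ we have $|Z_i|\le10$ for $i\le k_{n+1}$ and $Z_{k_{n+1}}=G\circ W+o(1)$, uniformly in $\zeta$ and in the approximate orbit. For large $M$, Cauchy's estimate shows that $\zeta$ is $(n+1)$-good. Thus \eqref{pull} gives \eqref{loss}.

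For any $\zeta\in E_n$ there is a $\tilde\zeta\in D(\zeta,r')$ with $W(\tilde\zeta)\in Y$. If $\tilde\zeta$ were in $E$ we would have $Z_{k_{n+1}}(\tilde\zeta)=G(W(\tilde\zeta))+o(1)$, and this has modulus greater than $10$ for large $M$. This gives \eqref{holes}. Finally \eqref{small} holds for $n+1$ when $M$ is large, and the induction is complete.
\end{proof}

\section{Persistent Tangencies}\label{tangencies}

Fix $b$ and $N$, and put $\beta=\log(1/|b|)$. We use a number $h>0$ which is small enough in terms of $b$ alone. The constants implied by $O(\cdot)$ are absolute. Put
$$
r_+=\frac h{100},\qquad r_-=\frac{|b|h}{200},\qquad \kappa=-\log(r_+r_-),\qquad\theta=1+\frac h\kappa .
$$
Since $h$ is small, we have $100\max(1,\beta)\le\kappa\le3\log(1/h)$ and $\theta^2<2$. Fix an integer $m$ with $\theta^{m-1}\ge20$.

We define a model function $P$ on a finite union $S$ of disjoint closed discs of three kinds.

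(1) \emph{Letters.} For each point of $h(\ZZ+i\ZZ)$ in $\overline D(0,1/2)$ we introduce a \emph{large letter} $\alpha$, with that point as its center $c_\alpha$ and with $r_\alpha=r_+$. In the same way the points of $h/2+h(\ZZ+i\ZZ)$ in $\overline D(0,1/2)$ give the \emph{small letters}, with $r_\alpha=r_-$. We put
$$
P(z)=(z-c_\alpha)/r_\alpha\quad\text{on }\overline D(c_\alpha,5r_\alpha).
$$

(2) \emph{Folds.} Choose distinct points $e_i$, $i\in\ZZ/m\ZZ$, of modulus $0.7$. Choose $\rho<1/100$ such that the discs $\overline D(e_i,2\rho)$ are disjoint, and put
$$
P(z)=(z-e_i)^2/\rho^2+\tau_i\quad\text{on }\overline D(e_i,2\rho).
$$
The constants $\tau_i$ will be fixed in Lemma \ref{gap}.

(3) \emph{Sinks.} We put $P=3n(1-b)$ on $\overline D(3n,1)$ for $n=1,\ldots,N$.

A function $p$ holomorphic near $S$ is \emph{admissible} if $|p-P|<\delta$ on $S$. The number $\delta\le\min(h,\rho)/2$ will also be fixed in Lemma \ref{gap}. For $p=P$ the points $(3n,3n)$ are fixed, with eigenvalues $\pm\sqrt b$. We take $\delta$ so small that $f$ has an attracting fixed point near each of them for every admissible $p$.

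We let $\cU$ be the open set of admissible polynomials of degree $d$. By Runge's theorem there is an admissible polynomial, and adding a small multiple of $z^d$ shows that $\cU\neq\emptyset$ for all large $d$.

In the next lemma we assume only that $|p-P|\le h$ on the discs of the first kind. By Rouch\'e's theorem $p$ then has inverse branches $g_\alpha$ on $D(0,3)$ with $|g_\alpha(w)-c_\alpha-r_\alpha w|\le hr_\alpha$. Therefore
\begin{equation}\label{branch}
|g_\alpha-c_\alpha|\le3r_\alpha,\qquad |g_\alpha'/r_\alpha-1|\le h\qquad\text{on }D(0,2).
\end{equation}
Let $\omega=\alpha_1\cdots\alpha_n$ be a word of length $|\omega|=n\ge1$, and let $x,y\in\DD$. We consider the equations
\begin{equation}\label{bvp}
z_0=x,\qquad z_{n+1}=y,\qquad z_t=g_{\alpha_t}(z_{t+1}-bz_{t-1})\quad(1\le t\le n).
\end{equation}
By \eqref{branch} the right hand sides define a contraction of $\DD^n$, in the maximum norm, into a compact subset of $D(0,0.6)^n$. So there is a unique solution in $\DD^n$. It is a piece of an orbit of $f$, and it depends holomorphically on $x$, $y$ and $p$. Following the implicit description of Palis and Yoccoz \cite{py}, we put
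$$
A_\omega(x,y)=z_1,\quad B_\omega(x,y)=z_n,\quad L_\omega=\partial_yA_\omega,\quad\lambda(\omega)=|L_\omega(0,0)| .
$$

\begin{lemma}\label{words}
The following hold on $\DD^2$.

(a) $|\partial_xz_t|\le h^t$ and $|\partial_yz_t|\le h^{n+1-t}$.

(b) $\partial_xB_\omega=(-b)^nL_\omega$.

(c) $L_\omega/(r_{\alpha_1}\cdots r_{\alpha_n})$ has a logarithm that is holomorphic in $x$, $y$, $p$ and is $O(hn)$.

(d) $L_\omega(x,y)=(1+O(h))L_\omega(0,0)$ and $\lambda(\omega\omega')=(1+O(h))\lambda(\omega)\lambda(\omega')$.
\end{lemma}

\begin{proof}
By uniqueness, $z_t=B_{\alpha_1\cdots\alpha_t}(x,z_{t+1})=A_{\alpha_t\cdots\alpha_n}(z_{t-1},y)$. Hence $\partial_yz_t=H_t\,\partial_yz_{t+1}$ and $\partial_xz_t=\tilde H_t\,\partial_xz_{t-1}$, where
$$
H_t=(\partial_yB_{\alpha_1\cdots\alpha_t})(x,z_{t+1}),\qquad \tilde H_t=(\partial_xA_{\alpha_t\cdots\alpha_n})(z_{t-1},y).
$$
Put $H_0=\tilde H_{n+1}=0$. Differentiating \eqref{bvp} gives
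$$
H_t=\frac{g_{\alpha_t}'}{1+bg_{\alpha_t}'H_{t-1}},\qquad \tilde H_t=\frac{-bg_{\alpha_t}'}{1-g_{\alpha_t}'\tilde H_{t+1}} .
$$
By induction both have modulus at most $h$, and $H_t/r_{\alpha_t}$ and $\tilde H_t/(-br_{\alpha_t})$ are $1+O(h)$. This proves (a), and also (c) since $L_\omega=\prod H_t$. We get (b) by taking Jacobians in $f^n(A_\omega(x,y),x)=(y,B_\omega(x,y))$.

The function $\log(\partial_yB_{\alpha_1\cdots\alpha_t}/r_{\alpha_t})$ is $O(h)$ on $\DD^2$, so it is $O(h)$-Lipschitz in its second variable on $D(0,0.6)$. When $y$ ranges over $\DD$ and $t<n$, the point $z_{t+1}$ stays in $D(0,0.6)$ and moves by at most $2h^{n-t}$. Summing over $t$, we see that $\log L_\omega$ varies by $O(h)$ with $y$. The same argument for $\partial_xB_\omega=\prod\tilde H_t$, together with (b), shows that it varies by $O(h)$ with $x$.

For the word $\omega\omega'$ we have $z_1=A_\omega(x,z_{n+1})$, $z_n=B_\omega(x,z_{n+1})$ and $z_{n+1}=A_{\omega'}(z_n,y)$. Hence
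$$
L_{\omega\omega'}(x,y)=\frac{L_\omega(x,z_{n+1})L_{\omega'}(z_n,y)}{1-\partial_xA_{\omega'}\,\partial_yB_\omega},
$$
and (d) follows.
\end{proof}

Next we describe a passage through a fold. Consider the holomorphic functions $\psi$ on $D(e_i,\rho)$ with
\begin{equation}\label{class}
|\psi'(x)-2(x-e_i)/\rho^2|\le1 .
\end{equation}
By Rouch\'e's theorem such a function has exactly one critical point, and it is simple. We write $\cv(\psi)$ for the critical value. In a family of such functions, the derivative of $\cv(\psi)$ with respect to the parameter is that of $\psi$, evaluated at the critical point. Since \eqref{class} is a convex condition, this gives
\begin{equation}\label{cvlip}
|\cv(\psi_1)-\cv(\psi_2)|\le\sup|\psi_1-\psi_2| .
\end{equation}

For admissible $p$, words $v$ and $u$, and $(s,x,y)\in\DD\times D(e_i,\rho)\times\DD$, put
$$
\Phi_{v,u}(s,x,y)=p(x)+bB_v(s,x)-A_u(x,y).
$$
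This function vanishes exactly when the piece of orbit from $s$ to $x$ along $v$ is continued by the piece from $x$ to $y$ along $u$. As a function of $x$ it satisfies \eqref{class}, because $\delta/\rho+2h\le1$. We denote its critical value by $T^i_{v,u}(s,y)$. Zeros of $T^i_{v,u}$ correspond to tangencies.

\begin{lemma}\label{gap}
We can choose the $\tau_i$, $\delta$ and an integer $\ell_*$ such that the following holds. For every admissible $p$, every $i$ and every $\ell\ge\ell_*$ there are words $v$ and $u$ of length $\ell$ with $|T^i_{v,u}(0,0)|\le h^\ell$ and
\begin{equation}\label{sizes}
\log\lambda(u)=-\frac{\kappa+\beta}2\ell+O(h\ell),\qquad\log\lambda(v)=-\frac{\kappa-\beta}2\ell+O(h\ell).
\end{equation}
\end{lemma}

\begin{proof}
We drop the index $i$. Put $\mu(v)=|b|^{|v|+1}\lambda(v)$ and $\Gamma=3/|b|^2$. By Lemma \ref{words}, up to factors $1+O(h)$, the derivatives of $\Phi_{v,u}$ in $s$ and in $y$ are constants of modulus $\mu(v)$ and $\lambda(u)$ respectively. The same is then true for $T_{v,u}$. We call two words of equal length \emph{linked} if
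$$
|T_{v,u}(0,0)|<\frac{\lambda(u)}{10}\qquad\text{and}\qquad\Gamma^{-1}h^{-1/2}<\frac{\lambda(u)}{\mu(v)}<\Gamma h^{-1/2}.
$$
We claim that a linked pair $(v,u)$ extends to a linked pair $(\alpha'v,u\alpha)$ in which one of the new letters is large and the other is small.

If $\lambda(u)/\mu(v)\le h^{-1/2}$ we take $\alpha$ large and $\alpha'$ small. This multiplies the ratio by $(1+O(h))2/|b|^2$, which lies in $(3/2,\Gamma)$. Otherwise we take $\alpha$ small and $\alpha'$ large, which multiplies it by $(1+O(h))/2$. In both cases the second condition is preserved. It remains to choose the centers.

By Rouch\'e's theorem $T_{v,u}(0,y_0)=0$ for some $|y_0|<1/5$. Choose $\alpha$ of the required kind with $|c_\alpha-y_0|\le h$. Then $A_{u\alpha}(x,0)=A_u(x,y')$, where $y'=B_{u\alpha}(x,0)$ is within $2h$ of $y_0$. So \eqref{cvlip} gives
$$
|T_{v,u\alpha}(0,0)|\le3h\lambda(u)\le3\Gamma h^{1/2}\mu(v)<\mu(v)/10 .
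$$
Hence $T_{v,u\alpha}(s_0,0)=0$ for some $|s_0|<1/5$. Choose $\alpha'$ of the required kind with $|c_{\alpha'}-s_0|\le h$. In the same way we get
$$
|T_{\alpha'v,u\alpha}(0,0)|\le3h\mu(v)\le3\Gamma h^{3/2}\lambda(u)<\lambda(u\alpha)/10,
$$
because $\lambda(u\alpha)\ge|b|h\lambda(u)/400$ and $h$ is small. This proves the claim.

To find a first linked pair, let $p=P$, let $u$ consist of $n$ copies of a large letter, and let $v$ consist of $n$ copies of a small letter. The ratio $\lambda(u)/\mu(v)$ is less than $h^{-1/2}$ for $n=1$, and each increase of $n$ multiplies it by a number in $(3/2,\Gamma)$. So the second condition holds for some $n$. Adding a constant to $\tau_i$ adds the same constant to $T^i_{v,u}$, so we can choose $\tau_i$ with $T^i_{v,u}(0,0)=0$. If $\delta$ is small, this one pair is linked for every $i$ and every admissible $p$.

The claim now gives linked pairs of every length $\ell\ge n$, and for these $|T_{v,u}(0,0)|\le\lambda(u)\le h^\ell$. Together $v$ and $u$ contain $\ell$ letters of each kind, so $\log\lambda(u)+\log\lambda(v)=-\kappa\ell+O(h\ell)$. The second condition says that $\log\lambda(u)-\log\lambda(v)+\beta\ell$ is bounded in terms of $b$ and $h$. For large $\ell$ this gives \eqref{sizes}.
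\end{proof}

\begin{remark}\label{allp}
The words depend on $p$. Once they are chosen, Lemma \ref{words}(c) shows that \eqref{sizes} remains valid for every other admissible $p$.
\end{remark}

\section{Prescribing the Return Maps}

We now prove Theorem \ref{realize}. By Runge's theorem there are polynomials $\pi_i$, $i\in\ZZ/m\ZZ$, with $\sum_i|\pi_i-\mathbf 1_i|\le h^2$ on $S$, where $\mathbf 1_i$ is the indicator function of $\overline D(e_i,2\rho)$. We assume that $d$ exceeds their degrees. Fix $p_0\in\cU$ and put
$$
p_a=p_0+\sum a_i\pi_i,\qquad |a|=\max|a_i| .
$$
Let $\e>0$ be any number so small that $p_a\in\cU$ for $|a|<2\e$. It suffices to find an $a$ with $|a|\le\e$ for which $p_a$ has the required property.

Let $\ell$ be a large integer, and for $j\ge0$ put
$$
\ell_j=\lceil\theta^j\ell\rceil,\qquad\eta_j=\exp(-\kappa\ell_j/4).
$$
Then $h^{\ell_j}\le\eta_j$ and $\sum_{i\ge j}\eta_i\le2\eta_j$. Until $\ell$ is fixed, $C$ denotes constants that may depend on all earlier choices, including $p_0$ and $\e$, but not on $\ell$, on the indices or on the words. The indices of $e_j$ and $a_j$ are read modulo $m$.

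A \emph{scheme} is a sequence $(v_j,u_j,\nu_j)_{j\ge0}$, where $v_j$ and $u_j$ are words of length $\ell_j$ and $\nu_j\in\CC$ satisfies $|\nu_j|\le\eta_j$. We fix a letter $\alpha_*$ and put
$$
\omega_{-1}=\alpha_*^{20\ell}v_0,\qquad\omega_j=u_jv_{j+1},\qquad\Phi_j=\Phi_{\omega_{j-1},\omega_j}\qquad(j\ge0).
$$
Here $\Phi_j$ is taken for $p_a$ at the fold $e_j$. Our orbits will visit the folds $e_0,e_1,\ldots$ in turn, following $\omega_j$ after visit number $j$. The functions $\Phi_j$ are holomorphic in $(s,x,y,a)$ and bounded by $C$, and Lemma \ref{words}(a) gives
\begin{equation}\label{trunc}
|\Phi_j(s,x,y)-\Phi_{v_j,u_j}(0,x,0)|\le2h^{\ell_j}.
\end{equation}

Given a scheme and $|a|<2\e$, we put $\xi_{-1}=0$ and define $\xi_j\in\overline D(e_j,\rho^2)$ by
\begin{equation}\label{centers}
\partial_x\Phi_j(\xi_{j-1},\xi_j,\xi_{j+1})=\nu_j\qquad(j\ge0).
\end{equation}
To see that this is possible, write $\partial_x\Phi_j=2(x-e_j)/\rho^2+\Psi_j$ with $|\Psi_j|\le1$. Then \eqref{centers} becomes
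\begin{equation}\label{fixed}
\xi_j=e_j+\tfrac12\rho^2\big(\nu_j-\Psi_j(\xi_{j-1},\xi_j,\xi_{j+1})\big).
\end{equation}
The right hand side maps $\prod_j\overline D(e_j,\rho^2)$ to itself. By Cauchy's estimates its Lipschitz constant in the supremum norm is at most $\frac12\rho^2(2/\rho+8)<\frac12$. So there is a unique solution, and it is holomorphic in $a$. We put
$$
F_j=\Phi_j(\xi_{j-1},\xi_j,\xi_{j+1}),\quad\gamma_j=\tfrac12\partial_x^2\Phi_j(\xi_{j-1},\xi_j,\xi_{j+1}),\quad L_j=L_{\omega_j}(\xi_j,\xi_{j+1}).
$$
Note that $|\rho^2\gamma_j-1|\le\rho$.

\begin{lemma}\label{depend}
For large $\ell$ the following hold on $\{|a|\le\e\}$.

(a) For every scheme and every $j$, the function $a\mapsto F_j(a)-a_j$ is $\frac12$-Lipschitz.

(b) Let $\eta\ge\eta_n$. Suppose that two schemes have the same words $v_j,u_j$ for $j\le n$, and that their numbers $\nu_j$, $j\le n$, differ by at most $\eta$. Evaluate them at parameters that differ by at most $\eta$. Then their values of $F_j$ and of $\gamma_j$ differ by at most $C\eta$ for $j\le n$, and their values of $\log L_j$ differ by at most $C\ell_j\eta$ for $j<n$.
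\end{lemma}

\begin{proof}
(a) We differentiate in a direction $\dot a$ with $|\dot a|=1$, and put $\dot p=\sum\dot a_i\pi_i$. Then $|\dot p(\xi_j)-\dot a_j|\le h^2$. On the discs of the first kind we have $|\dot p|\le h^2$. So all $A_\omega$ and $B_\omega$ are defined and bounded by $1$ for $p_a+\zeta\dot p$ with $|\zeta|\le1/(2h)$, and their derivatives in the direction $\dot a$ are at most $2h$. The derivatives of the points $\xi_i$ are at most $C$ by Cauchy's estimate. The three partial derivatives of $\Phi_j$ at $(\xi_{j-1},\xi_j,\xi_{j+1})$ are at most $\eta_j$, by Lemma \ref{words}(a) and \eqref{centers}. Altogether the derivative of $F_j-a_j$ is at most $h^2+4h+C\eta_0\le\frac12$.

(b) For $j<n$ the two schemes have the same function $\Phi_j$. For $j=n$ the two functions, evaluated at the same $s,x,a$ and at any two values of $y$, differ by at most $4h^{\ell_n}$ by \eqref{trunc}. Their first two derivatives in $x$ therefore differ by at most $C\eta$ on $\overline D(e_n,\rho^2)$. Let $M$ be the largest difference between the two values of $\xi_j$ for $j\le n$. Cauchy's estimates and \eqref{fixed} give $M\le M/2+C\eta$. The bounds for $F_j$ and $\gamma_j$ follow. The bound for $\log L_j$ follows from Lemma \ref{words}(c) and Cauchy's estimates.
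\end{proof}

We say that a quantity with index $j$ has \emph{order} $c$ if its modulus is
$$
\exp(-(c+O(h))\ell_j).
$$
For large $\ell$ we have $\kappa(\ell_{j+1}-\ell_j)=O(h\ell_j)$. So an order $c=O(\kappa)$ is not changed by shifting the index by one or two, nor by a factor such as $C\ell_j$. If the pairs $(v_j,u_j)$ and $(v_{j+1},u_{j+1})$ come from Lemma \ref{gap}, then $\lambda(\omega_j)$ and $L_j$ have order $\kappa$, by Lemma \ref{words}(d) and Remark \ref{allp}.

The maps that we want to realize are
$$
q_{2k}=Q_k,\qquad q_{2k+1}(X)=X .
$$

\begin{lemma}\label{select}
For large $\ell$ there are a scheme, a parameter $|a|\le\e$, and non-zero numbers $\sigma_j$ and $\hat L_j$ such that:

(a) $\hat L_j$ and $\lambda(\omega_j)$ have order $\kappa$, while $\sigma_j$ has order $3\kappa/2$ for even $j$ and $2\kappa$ for odd $j$;

(b) $|F_j-q_j(0)\hat L_j\sigma_{j+1}|\le e^{-4\kappa\ell_j}$ and $\nu_j\sigma_j=q_j'(0)\hat L_j\sigma_{j+1}$;

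(c) $|L_j/\hat L_j-1|\le C\ell_j\eta_j$, and $|\gamma_j\sigma_j^2/(\hat L_j\sigma_{j+1})-1|\le C\eta_j$ for even $j$.
\end{lemma}

\begin{proof}
For even $j$ we put $\sigma_j=\exp(-3\kappa\ell_j/2)$. We begin with arbitrary words, with all $\nu_j=0$, with target values $F_j^*=0$, and with the parameter $a^{(-1)}=0$. Put $\eta_{-1}=\eta_0$.

At stage $n\ge0$ we give $v_n$ and $u_n$ their final values, and if $n\ge1$ we do the same for $\nu_{n-1}$ and $F^*_{n-1}$. We then find a parameter $a^{(n)}$ such that, for the current scheme and targets,
\begin{equation}\label{window}
|a^{(n)}-a^{(n-1)}|\le C\eta_{n-1},\qquad F_j(a^{(n)})=F_j^*\quad\text{for }j\in I_n,
\end{equation}
where $I_n=\{j\ge0\mid n-m<j\le n\}$. There are three steps.

First we choose $(v_n,u_n)$ by Lemma \ref{gap}, for the fold $e_n$, the length $\ell_n$ and the parameter $a^{(n-1)}$.

Second, if $n\ge1$, let $j=n-1$. Let $\hat L_j$ and $\hat\gamma_j$ be the values of $L_j$ and $\gamma_j$ for the current scheme at $a^{(n-1)}$. If $j$ is even we put $\sigma_{j+1}=\hat\gamma_j\sigma_j^2/\hat L_j$, which has order $2\kappa$. For either parity we put
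$$
\nu_j=q_j'(0)\hat L_j\sigma_{j+1}/\sigma_j,\qquad F_j^*=q_j(0)\hat L_j\sigma_{j+1}.
$$
The order of $\hat L_j\sigma_{j+1}/\sigma_j$ is $3\kappa/2$ for even $j$ and $\kappa/2$ for odd $j$. So $|\nu_j|$ and $|F_j^*|$ are at most $\eta_j$, and we still have a scheme.

Third, we correct the parameter. By the previous stage and Lemma \ref{depend}(b), applied with $n-1$ in place of $n$, we have
$$
|F_j(a^{(n-1)})-F_j^*|\le C\eta_{n-1}
$$
for $j\in I_n\setminus\{n\}$. This also holds for $j=n$. Indeed $\nu_n$ and $F_n^*$ are still $0$, so $F_n$ is a critical value, and Lemma \ref{gap}, \eqref{cvlip} and \eqref{trunc} give $|F_n(a^{(n-1)})|\le3h^{\ell_n}$. The indices in $I_n$ are distinct modulo $m$. We keep the other coordinates of $a$ fixed, if there are any, and consider the map
$$
(a_j)_{j\in I_n}\mapsto(a_j-F_j(a)+F_j^*)_{j\in I_n}.
$$
By Lemma \ref{depend}(a) it is a $\frac12$-contraction of the closed polydisc of radius $2C\eta_{n-1}$ around $a^{(n-1)}$. Its fixed point satisfies \eqref{window}. The constant does not grow with $n$, because the equations of the previous stage were solved exactly. For large $\ell$ all these polydiscs therefore lie in $\{|a|\le\e\}$.

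Let $a=\lim a^{(n)}$, so that $|a-a^{(n)}|\le C\eta_n$, and take the scheme with all its final values. We compare it with the scheme at the end of stage $n=j+m-1$. Since $\theta^{m-1}\ge20$, Lemma \ref{depend}(b) gives
$$
|F_j-F_j^*|\le C\eta_{j+m-1}\le e^{-4\kappa\ell_j}.
$$
This proves (b). When $\hat L_j$ and $\hat\gamma_j$ were recorded, the words were final up to the index $j+1$, and the parameter and the numbers $\nu_i$ were within $C\eta_j$ of their final values. So Lemma \ref{depend}(b) with $n=j+1$ gives (c).
\end{proof}

We keep this scheme and this parameter, and we put $R_j=\exp(\beta\ell_j/4)$.

\begin{lemma}\label{passage}
Let $\ell$ be large and let $|X|\le R_j$. Suppose that $s\in\DD$ if $j=0$, and that $|s-\xi_{j-1}|\le|\sigma_{j-1}|R_j$ if $j\ge1$. Then there is a $Y$ with $|Y-q_j(X)|<e^{-\beta\ell_j}$ and
$$
\Phi_j(s,\ \xi_j+\sigma_jX,\ \xi_{j+1}+\sigma_{j+1}Y)=0 .
$$
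\end{lemma}

\begin{proof}
Let $|Y|\le3R_j^2$, and put $x=\xi_j+\sigma_jX$ and $y=\xi_{j+1}+\sigma_{j+1}Y$. Both $|x-\xi_j|$ and $|y-\xi_{j+1}|$ are at most $\eta_j$. Since $|q_j(X)|\le2R_j^2$, by Rouch\'e's theorem it is enough to show that
\begin{equation}\label{rescaled}
\left|\frac{\Phi_j(s,x,y)}{\hat L_j\sigma_{j+1}}-(q_j(X)-Y)\right|<e^{-\beta\ell_j}.
\end{equation}
The denominator has order $3\kappa$ for even $j$ and $5\kappa/2$ for odd $j$. We treat the three variables in turn.

For $j\ge1$, Lemma \ref{words} shows that replacing $s$ by $\xi_{j-1}$ changes the quotient by at most
$$
2|b|^{\ell_{j-1}+\ell_j}\,\frac{\lambda(\omega_{j-1})}{|\hat L_j|}\,\frac{|\sigma_{j-1}|}{|\sigma_{j+1}|}\,R_j .
$$
Both fractions have order $0$, so this has order $2\beta-\beta/4$. For $j=0$ the change is at most $h^{20\ell}/|\hat L_0\sigma_1|\le e^{-3\kappa\ell}$.

By Lemma \ref{words}(c) and Lemma \ref{select}(c), we have $|L_{\omega_j}(x,\cdot)/\hat L_j-1|\le C\ell_j\eta_j$ on the segment from $\xi_{j+1}$ to $y$. Hence
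$$
\left|\frac{\Phi_j(\xi_{j-1},x,y)-\Phi_j(\xi_{j-1},x,\xi_{j+1})}{\hat L_j\sigma_{j+1}}+Y\right|\le C\ell_j\eta_jR_j^2 .
$$

Finally, $\Phi_j(\xi_{j-1},x,\xi_{j+1})$ differs from $F_j+\nu_j\sigma_jX+\gamma_j\sigma_j^2X^2$ by at most $C|\sigma_jX|^3$. After division by $\hat L_j\sigma_{j+1}$ it is within $C\eta_jR_j^3$ of $q_j(X)$. For even $j$ this follows from Lemma \ref{select}(b) and (c). For odd $j$ it follows from Lemma \ref{select}(b) and the fact that $\sigma_j^2/(\hat L_j\sigma_{j+1})$ has order $3\kappa/2$.

Since $\kappa\ge100\beta$, the total error is at most $\exp(-(7\beta/4+O(h))\ell_j)$. As $h$ is small compared with $\beta$, this proves \eqref{rescaled}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{realize}]
Let $p=p_a$. Put $t_0=0$ and $t_{j+1}=t_j+|\omega_j|+1$. We consider the orbits with
\begin{equation}\label{start}
z_0=\xi_0+\sigma_0\zeta,\qquad z_{-1}=B_{\omega_{-1}}(s,z_0),\qquad s,\zeta\in\DD,
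\end{equation}
and we write $X_j=(z_{t_j}-\xi_j)/\sigma_j$. We claim that if $|X_i|\le R_i$ for all $i\le j$, then $z_{t_j},\ldots,z_{t_{j+1}}$ lie in $\DD$ and solve \eqref{bvp} for the word $\omega_j$, and
\begin{equation}\label{step}
|X_{j+1}-q_j(X_j)|<e^{-\beta\ell_j}.
\end{equation}
Indeed, by induction $z_{t_j-1}=B_{\omega_{j-1}}(s',z_{t_j})$, where $s'=s$ for $j=0$ and $s'=z_{t_{j-1}}$ otherwise. Lemma \ref{passage} gives a point $y=\xi_{j+1}+\sigma_{j+1}Y$ with
$$
z_{t_j+1}=p(z_{t_j})+bz_{t_j-1}=A_{\omega_j}(z_{t_j},y).
$$
So the orbit shares two consecutive terms with the solution of \eqref{bvp} from $z_{t_j}$ to $y$. The two coincide, $X_{j+1}=Y$, and the claim follows.

We put $\Theta=\theta^2$, $n_k=t_{2k}$ and $\chi_k(z,w)=(z-\xi_{2k})/\sigma_{2k}$, so that $Z_k=X_{2k}$. We fix $\ell$ so large that, in addition to the earlier requirements,
$$
300\exp(2\Theta^k)\le R_{2k},\qquad2e^{-\beta\ell_{2k}}\le\e_k\qquad\text{for all }k .
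$$
The bound on $\chi_k$ holds, with a constant that depends on $\ell$. Suppose that $|Z_i|\le10\exp(\Theta^i)$ for $i\le k$. Then \eqref{step} shows inductively that $|X_j|\le R_j$ for all $j\le2k+1$. So the orbit stays in $\DD^2$ up to the time $n_{k+1}$, and \eqref{step} for $j=2k$ and $j=2k+1$ gives $|Z_{k+1}-Q_k(Z_k)|\le\e_k$.

It remains to find $\phi$. Let $z_*$ be the fixed point of the contraction $z\mapsto g_{\alpha_*}((1-b)z)$ of $\DD$. Then $(z_*,z_*)$ is fixed by $f$, and it is a saddle since $|p'(z_*)|>2$. By Theorem \ref{BS} its stable manifold meets $V$. So some forward image $V'$ of $V$ contains a point $(y_1,y_0)$ whose orbit $y_0,y_1,\ldots$ lies in $\DD$ and satisfies $y_t=g_{\alpha_*}(y_{t+1}-by_{t-1})$ for all $t\ge1$.

Choose $r$ with $D(y_1,r)\times D(y_0,r)\subset V'\cap\DD^2$, and let $\omega=\alpha_*^M\omega_{-1}$. We have $y_1=A_{\alpha_*^M}(y_0,y_{M+1})$, and $A_\omega(x,y)=A_{\alpha_*^M}(x,y')$ for some $y'\in\DD$. For large $M$, Lemma \ref{words}(a) therefore gives
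$$
|A_\omega(x,y)-y_1|\le hr+2h^M<r\qquad\text{for }x\in D(y_0,r),\ y\in\DD .
$$
With $x=y_0+r\zeta'$ and $y=\xi_0+\sigma_0\zeta$ we define
$$
\phi(\zeta',\zeta)=(y,B_\omega(x,y))=f^{|\omega|}(A_\omega(x,y),x)\in f^{|\omega|}(V').
$$
The first expression determines $y$ and the second determines $x$, so $\phi$ is injective. Since $\omega$ ends with $\omega_{-1}$, every point of the image has the form \eqref{start}, and $Z_0(\phi(\zeta',\zeta))=\zeta$.
\end{proof}

\section{Boundaries of Positive Volume}

A point at which the $Z_k$ become large need not escape to infinity under $f$. We only know that our description of its orbit breaks down. The last step is to show that this happens too fast to be possible near a density point inside the interior of $K^+$.

\begin{proof}[Proof of Theorem \ref{main}]
Take the sequence $Q_0,Q_1,\ldots$ from Theorem \ref{plane}, and let $p$ belong to the dense subset of $\cU$ given by Theorem \ref{realize}. Since $p$ is admissible, $f$ has at least $N$ attracting fixed points. Let $\Omega$ be the basin of any attracting fixed point. It is biholomorphic to $\CC^2$ by \cite{rr} and it lies in $K^+$, so it is a Fatou-Bieberbach domain. By Theorem \ref{BS} we have $\partial\Omega=J^+$. Since $\overline\Omega\subset K^+$, no point of $J^+$ is interior to $\overline\Omega$. Hence $\partial\overline\Omega=\partial\Omega$.

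Let $V$ be an open set that meets $J^+$, and let $\phi:\DD^2\to f^n(V)$ be as in Theorem \ref{realize}. We fix $\zeta'\in\DD$ and regard $Z_k(\phi(\zeta',\zeta))$ as a function of $\zeta$, still denoted by $Z_k$. These functions form an approximate orbit. Let $E$ be the corresponding set, which is closed in $\DD$. Theorem \ref{realize} shows that $\phi(\zeta',\zeta)\in K^+$ for $\zeta\in E$.

The functions
$$
u_k=\Theta^{-k}\log^+(|Z_k|/10)
$$
are subharmonic on $\DD$ and vanish on $E$. We claim that for each $\zeta\notin E$ there is a $k$ with $u_k(\zeta)>1$. Otherwise $|Z_{k+1}-Q_k(Z_k)|\le\e_k$ at $\zeta$ for all $k$. Some $|Z_k(\zeta)|$ exceeds $10$, so by \eqref{escape} the numbers $\log|Z_k(\zeta)|$ grow at least like a positive multiple of $2^k$. Since $\Theta<2$, this contradicts $u_k(\zeta)\le1$.

Let $\zeta_0\in\DD\cap\partial E$ be a Lebesgue density point of $E$, and suppose that $\phi(\zeta',\zeta_0)$ is an interior point of $K^+$. Then the iterates of $f$ are uniformly bounded near this point. By the bound on $\chi_k$ there is a constant $C'$ such that $u_k\le C'$ for all $k$ on a fixed neighborhood of $\zeta_0$. Take $\zeta\notin E$ with $r=|\zeta-\zeta_0|$ small, and take $k$ with $u_k(\zeta)>1$. The sub-mean value inequality on $D(\zeta,r)$ gives
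$$
1<u_k(\zeta)\le C'\,\frac{\area(D(\zeta_0,2r)\setminus E)}{\pi r^2}.
$$
We can take $r$ arbitrarily small, and the right hand side tends to $0$ with $r$. This contradiction shows that $\phi(\zeta',\zeta_0)\in J^+$.

By Theorem \ref{plane} and the Lebesgue density theorem, such points $\zeta_0$ form a set of positive area. This holds for every $\zeta'$, so the relatively closed set $\phi^{-1}(J^+)\subset\DD^2$ has positive volume by Fubini's theorem. The map $f^{-n}\circ\phi$ is biholomorphic onto an open subset of $V$, and $J^+$ is invariant. Therefore $V\cap J^+$ has positive volume.
\end{proof}

\begin{corollary}
For every $n\ge2$ there is a polynomial automorphism of $\CC^n$ with an attracting fixed point whose basin $\Omega\cong\CC^n$ has a non-empty boundary $\partial\Omega=\partial\overline\Omega$ of positive $2n$-dimensional Lebesgue measure near each of its points.
\end{corollary}

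\begin{proof}
Take the product of a map from Theorem \ref{main} with the map $u\mapsto u/2$ of $\CC^{n-2}$. The basin and its boundary are multiplied by $\CC^{n-2}$.
\end{proof}

The degree in Theorem \ref{main} comes from Runge's theorem and we have not estimated it. Our proof needs many independent parameters, and it leaves open whether $J^+$ can have positive volume for a quadratic H\'enon map.

\end{document}
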